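\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\PSL}{\textup{PSL}(2,\mathbb{C})}
\newcommand{\SL}{\textup{SL}(2,\mathbb{C})}

\title{A dimension gap for the boundary of a deformation space of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact hyperbolizable $3$-manifold whose boundary components have genus at least two. We show that the boundary of the deformation space $AH(M)$ has Hausdorff dimension strictly less than the real dimension of the character variety. This applies to Schottky space of every rank and to quasi-Fuchsian space of every genus. We prove the same for the Bers boundary of the Teichm\"uller space of every closed hyperbolic surface.
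\end{abstract}

\section{Introduction}

In this paper we bound the size of the boundary of a deformation space of Kleinian groups by following the sensitivity of traces out a degenerate end. Let $M$ be a compact, orientable, hyperbolizable $3$-manifold with nonempty boundary, all of whose components have genus at least two. The $\PSL$-character variety $\mathcal X(M)$ of $\pi_1(M)$ contains the closed set $AH(M)$ of discrete and faithful characters. Along this set it has complex dimension $3|\chi(M)|$. Our main result is the following.

\begin{theorem}\label{main}
There exists $\delta>0$, depending only on $\chi(M)$, such that
$$\dim_H\partial AH(M)\le 6|\chi(M)|-\delta .$$
\end{theorem}

The method also applies to slices. Let $X$ be a closed Riemann surface of genus $g\ge2$. The Bers embedding identifies Teichm\"uller space with a bounded domain $\mathcal B_X$ in the space $Q(X)\cong\C^{3g-3}$ of holomorphic quadratic differentials.

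\begin{theorem}\label{bers}
There exists $\delta>0$, depending only on $g$, such that $\dim_H\partial\mathcal B_X\le 6g-6-\delta$ for every $X$.
\end{theorem}

These boundaries are known to be complicated. Cusps are dense in the Bers boundary (McMullen \cite{cusps}), and $AH(M)$ need not be locally connected (Bromberg \cite{brom}, Magid \cite{magid}). Their counterpart in Sullivan's dictionary is the boundary of the Mandelbrot set, which has full Hausdorff dimension by a theorem of Shishikura \cite{shi}. Theorems \ref{main} and \ref{bers} show that the Kleinian analogue of Shishikura's theorem fails. We know of no earlier published upper bound for these dimensions.

Minsky \cite{out} observed that almost every representation of a free group in $\PSL$ is either discrete and faithful or has dense image. This leaves undecided the size of the set of discrete representations that are not Schottky. Taking $M$ to be a handlebody, we obtain the following.

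\begin{corollary}\label{free}
Let $n\ge2$. Outside a set of Hausdorff dimension less than $6n$, every $n$-tuple in $\PSL$ either freely generates a Schottky group or generates a dense subgroup.
\end{corollary}

The proof draws on several existing ideas. The geometry of an end comes from the model manifold of Minsky and Brock-Canary-Minsky \cite{elc1,elc2}. That a deformation grows exponentially with depth in the convex core is the inflexibility phenomenon of McMullen \cite{renorm} and Brock-Bromberg \cite{bb}. We need a version that counts all the blocks of the model and the twisting of its tubes. We derive it from the Matsushima-Murakami formula, cutting off model deformations in the manner of Hodgson-Kerckhoff \cite{hk}. To pass from expansion to holes we use Pliss's selection of times \cite{pliss} and Zalcman's rescaling \cite{zal}. The final count is a variant of the mean porosity estimate of Koskela-Rohde \cite{kr}.

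The paper is arranged as follows. In section \ref{blocks} we state a general result, Theorem \ref{family}, and show that the traces in a block are governed by those in earlier blocks together with one twisting function. In section \ref{growth} we prove that derivatives of traces grow exponentially. In section \ref{cover} we deduce that, at a definite proportion of scales, a degenerate parameter lies either near a ball of indiscrete or unfaithful parameters or very near one of a small number of real hypersurfaces. The theorems then follow by counting cubes.

\section{Blocks, tubes and traces}\label{blocks}

The aim of this section is to control the traces in one block of a degenerate end in terms of the preceding blocks. Let $\Gamma=\pi_1(M)$ and let $\rho_\lambda:\Gamma\to\SL$ depend holomorphically on $\lambda$ in an open subset of $\C^p$. When $\rho_\lambda$ is discrete and faithful, write $N=\H^3/\rho_\lambda(\Gamma)$. Let $E\to N$ be the flat $\mathfrak{sl}_2(\C)$-bundle with its usual metric. Differentiating the family gives a linear map $\C^p\to H^1(N;E)$.

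\begin{definition}
A parameter $\lambda$ is \emph{admissible} if $\rho_\lambda$ is discrete and faithful without parabolics, and $N$ has a degenerate end with the following property. Every class in $H^1(N;E)$ that is represented by a closed $L^2$ form on the complement of a product neighborhood of this end lies in the image of $\C^p$.
\end{definition}

\begin{theorem}\label{family}
The set of admissible parameters has Hausdorff dimension at most $2p-\delta$, where $\delta>0$ depends only on $p$ and $\chi(M)$.
\end{theorem}

Constants depending only on $p$ and $\chi(M)$ are called \emph{uniform}. The letters $c$ and $C$ denote positive uniform constants that may change from line to line. Note that the ends of $N$ have genus at most $1+|\chi(M)|$.

A \emph{block} is obtained from $D\times[-1,1]$, where $D$ is a one-holed torus or a four-holed sphere, by removing two trenches
$$\textup{collar}(\gamma)\times[-1,-\tfrac12)\quad\text{and}\quad\textup{collar}(\gamma')\times(\tfrac12,1].$$
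Here $\gamma$ and $\gamma'$ are distinct essential nonperipheral simple curves with the least possible intersection number. What remains of $D\times\{-1\}$ and of $D\times\{1\}$ consists of pairs of pants, called \emph{lower} and \emph{upper}. The rest of the boundary consists of at most six annuli.

\begin{theorem}[Model manifold]\label{model}
Suppose $N$ has no cusps, and let $S\times[0,\infty)$ be a neighborhood of a degenerate end, where $S$ has genus $g$. Outside a compact set it is a union of blocks $B_1,B_2,\dots$ and solid tori, with disjoint interiors, such that the following hold.
\begin{enumerate}
\item The blocks correspond in order to the elementary moves in a sequence of pants decompositions of $S$. Each curve occurs in finitely many consecutive decompositions. Each upper pair of pants is glued to a lower pair of pants of a later block.
\item There is one solid torus $V(\gamma)$ for each curve $\gamma$. Except for the initial curves, $\partial V(\gamma)$ is the union of the annuli with core $\gamma$. Up to homeomorphism, and after inserting products between glued pants, $B_i$ lies in $S\times[i-1,i]$ in the evident way and $V(\gamma)$ is the product of a collar with an interval.
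\item The union of the blocks is uniformly bi-Lipschitz to a union of copies of two fixed Riemannian blocks, glued by isometries.
\item Given $\epsilon$ and $R$ there exists $R'=R'(\epsilon,R,g)$ with the following property. Far enough out the end, every point of injectivity radius at least $\epsilon$ is within $R'$ of a block, and two blocks at distance at most $R$ are joined by a chain of at most $R'$ adjacent blocks.
\end{enumerate}
\end{theorem}

\begin{proof}
For surface groups, and hence for incompressible ends, this is the model of \cite[\S8]{elc1} together with the Bilipschitz Model Theorem of \cite{elc2}. For a compressible end, there is a bi-Lipschitz homeomorphism $F$ from a neighborhood of the degenerate end of a surface group manifold $N_0$ onto a neighborhood of the given end (see \cite{bow} and the appendix of \cite{mj}). We explain why its constant can be made uniform.

Take points of $N_0$ that exit the end while remaining in the $\epsilon$-thick part. Based at these points and their images, $N_0$ and $N$ subconverge to complete manifolds whose injectivity radius is bounded above \cite{cover}. The map $F$ subconverges to a bi-Lipschitz homeomorphism between them. Such manifolds are quasi-isometrically rigid \cite[Chapter 2]{renorm}. So the limit map is homotopic to an isometry, with tracks bounded in terms of $F$.

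Thus $F$ is boundedly homotopic to an almost isometric embedding on a large ball about any far thick point. These embeddings almost agree on overlaps, because isometries of $\H^3$ at bounded distance coincide. A partition of unity assembles them into an almost isometric immersion of the far thick part. The immersion is injective, since two points with the same image are a bounded distance apart and so lie in one of the balls. It takes the boundary of each Margulis tube close to the boundary of the corresponding tube, and it preserves meridians. It therefore extends over the tubes to a homeomorphism between neighborhoods of the ends. Letting $\epsilon$ decrease slowly out the end, we use this homeomorphism to transport the model of $N_0$.
\end{proof}

Until further notice we fix an admissible $\lambda$ and a model of its end, and write $\rho=\rho_\lambda$. The pairs of pants that join a block of index at most $i$ to a block of index greater than $i$ form \emph{level $i$}. There are at most $2g-2$ of them.

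Far out the end, a loop of bounded length that is essential in $S\times[0,\infty)$ is essential in $N$, for otherwise it would bound a disc of bounded diameter. After discarding finitely many blocks, the two generators of each pants group therefore do not commute in $\Gamma$. By the Margulis lemma the injectivity radius on the blocks is at least $c$. Up to conjugation, the restrictions of $\rho$ to block groups and pants groups lie in a uniform compact set of representations. These are nonelementary \cite{jor}, and the cores of the annuli have noncentral image.

In each of the two standard blocks fix a finite list of loops whose traces generate the trace ring, including the cores of all the annuli. Let $\mathcal L_i$ be the resulting list in $B_i$. For $\rho'=\rho_{\lambda'}$ put
$$u_i(\lambda')=\max_{\alpha\in\mathcal L_i}|\tr\rho'(\alpha)-\tr\rho(\alpha)|.$$
At an irreducible representation of a free group, these traces embed a slice transverse to the conjugation orbit. By compactness this gives the following.

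Fix a base point in each pair of pants. For $x\in\H^3$ let $\|\cdot\|_x$ be the operator norm determined by $x$, so that $\|\cdot\|_x\le e^{d(x,y)}\|\cdot\|_y$. Consider a set of blocks and a ball about $\lambda$ on which $u=\max u_j$, taken over these blocks, is less than a small uniform constant. For each lift $x$ of a base point in these blocks there is $h_x\in\SL$, continuous in $\lambda'$ and equal to $I$ at $\lambda$, with
$$\|h_x^{-1}\rho'(\alpha)h_x-\rho(\alpha)\|_x\le Cu$$
for the generators $\alpha$ of the pants group at $x$. We choose these elements equivariantly, so that $h_{\rho(\alpha)x}=\rho'(\alpha)h_x\rho(\alpha)^{-1}$ for $\alpha\in\Gamma$. A single conjugation works for a whole block, and pants groups are irreducible. So if $x$ and $y$ are joined by the lift of a bounded path in one of the blocks, then
\begin{equation}\label{step}
\|h_x^{-1}h_y-I\|_x\le Cu .
\end{equation}
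If $y=\rho(\alpha)x$ then $h_x^{-1}\rho'(\alpha)h_x=h_x^{-1}h_y\,\rho(\alpha)$. In particular, on the ball, the trace of any loop in these blocks is bounded in terms of its length.

We now turn to the solid tori. Choose $i_0$ so large that the initial curves and pants have all been removed. For $i>i_0$ let $\gamma=\gamma_i$ be the curve removed by $B_i$, and let $H=H_i\ge2$ be the number of annuli in $\partial V(\gamma)$. One of them lies in $B_i$ and the others lie in earlier blocks. Hence
\begin{equation}\label{sumH}
\sum_{i_0<i\le n}H_i\le 6n .
\end{equation}

Let $x$ be a lift of the base point of a lower pair of pants of $B_i$. Base $\gamma$ there and put $A=\rho(\gamma)$. There are two natural paths to the base point of the lower pair of pants on the other side of $\gamma$. The path $e$ crosses the annulus of $B_i$ and has bounded length. The path $e'$ follows $\partial V(\gamma)$ the other way round, visiting the base points of the pants that it passes. It has length at most $CH$ and lies in earlier blocks. If their lifts from $x$ end at $y$ and $y'$, then
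$$y=A^ky'$$
for an integer $k=k_i$. Put $\Theta=\Theta_i=\exp\sqrt{H}$.

\begin{lemma}\label{diam}
The lift of $e'$ has diameter at most $C\sqrt H$. In particular $\|A^k\|_x\le\Theta^C$.
\end{lemma}

\begin{proof}
Let $L$ be the complex length of $A$. A point at distance $r$ from the axis is moved a distance $d$ given by
$$\sinh^2(d/2)=\sinh^2(\operatorname{Re}L/2)+|\sinh(L/2)|^2\sinh^2r.$$
Along the lift we have $c\le d\le C$. So the lift stays at distance $R+O(1)$ from the axis, where $e^{-R}=|\sinh(L/2)|$. At least $H/6$ blocks lie within $R+C$ of a closed geodesic of bounded length, and comparing volumes gives $H\le Ce^{2R}$.

If $R$ is bounded we are done. Otherwise the axial and angular coordinates vary by at most $CHe^{-R}$ along the lift. The distance formula in cylindrical coordinates then bounds the hyperbolic cosine of the diameter by $CH^2\exp(CHe^{-R})$, and $He^{-R}\le C\sqrt H$.
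\end{proof}

Call $\gamma$ \emph{short} if $\tr A$ is within a small uniform distance of $\pm2$. In that case $A=\pm\exp Y$, where $Y^2=l^2I$, the number $l\ne0$ is small, and $c\le\|Y\|_x\le C$. Write
$$kl=\pi\sqrt{-1}\,m+wl,\qquad m\in\mathbb Z,\quad|\Im(wl)|\le\pi/2,$$
so that $A^k=\pm\exp(wY)$. Put $\sigma=\sigma_i=|k-w|/|l|^2$. If $\gamma$ is not short, put $\sigma=0$. We define the \emph{weight} $W_i$ and the \emph{total weight} $T_n$ by
$$W_i=H_i+\log^+\sigma_i,\qquad T_n=\sum_{i_0<i\le n}W_i .$$

\begin{lemma}\label{twist}
The integer $k$ is bounded in terms of $W_i$, and $\sigma\,|\Im\tr A|\le\Theta^C$. Moreover, suppose that $A'\in\SL$ and $\|A'-A\|_x\le u$, and put $f=\sigma(\tr A'-\tr A)$. If $|f|+\Theta^Cu\le c$, then
$$c|f|-\Theta^Cu\ \le\ \|A'^kA^{-k}-I\|_x\ \le\ C|f|+\Theta^Cu .$$
\end{lemma}

\begin{proof}
If $\gamma$ is not short, then $R$ and $H$ are bounded. The axis passes near a block, so the translation length is at least $c$. Lemma \ref{diam} then bounds $k$, and all the assertions follow.

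Suppose $\gamma$ is short. We have $\exp(wY)=\cosh(wl)I+l^{-1}\sinh(wl)Y$, and $|\sinh\zeta|\ge\frac2\pi|\zeta|$ when $|\Im\zeta|\le\pi/2$. So Lemma \ref{diam} gives $|w|+e^{|wl|}\le\Theta^C$. Hence $|k|\le\Theta^C+\sigma$.

If $m\neq0$, then $l^2=-\pi^2m^2/(k-w)^2$ with $k$ real. It follows that
$$|\Im l^2|\le C|l|^2|w|/|k-w|=C|w|/\sigma.$$
This bounds $\Im\tr A$, because $2\cosh l$ is a real power series in $l^2$.

Write $A'=\pm\exp Y'$ with $Y'^2=l'^2I$. Since $\|\exp(swY)\|_x\le\Theta^C$ for $0\le s\le1$, variation of constants gives
$$\exp(wY')\exp(-wY)=I+O(\Theta^Cu).$$
This finishes the proof if $m=0$. Otherwise $|k-w|\ge\pi/|l|\ge1$, and $|l'^2/l^2-1|$ is comparable to $|f|/|k-w|$. Choose the sign of $l'$ so that $l'/l$ is near $1$, and put $z=(k-w)(1-l/l')$. Then $|z|$ is comparable to $|f|$, and $kl'=\pi\sqrt{-1}\,m+(w+z)l'$. Therefore
$$A'^kA^{-k}=\exp(zY')\exp(wY')\exp(-wY),$$
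which gives both inequalities.
\end{proof}

The \emph{twisting function} of $B_i$ is $f_i(\lambda')=\sigma_i\big(\tr\rho'(\gamma_i)-\tr\rho(\gamma_i)\big)$.

\begin{lemma}\label{propagate}
Let $i>i_0$. On any ball about $\lambda$ on which the right side is at most $c$,
\begin{equation}\label{forward}
u_i\le C|f_i|+\Theta_i^C\max_{j<i}u_j .
\end{equation}
On a sufficiently small ball about $\lambda$,
\begin{equation}\label{backward}
|f_i|\le\Theta_i^C\max_{j\le i}u_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\max_{j<i}u_j$ and $A'=h_x^{-1}\rho'(\gamma)h_x$, so that $\|A'-A\|_x\le Cu$. Multiplying the estimates (\ref{step}) along $e'$ and using Lemma \ref{diam} gives $h_x^{-1}h_{y'}=I+O(\Theta^Cu)$. By equivariance,
$$h_x^{-1}h_y=A'^k\,h_x^{-1}h_{y'}\,A^{-k}=A'^kA^{-k}\big(I+O(\Theta^Cu)\big).$$
The group of $B_i$ is generated by the pants group at $x$ together with either the pants group at $y$ or the element taking $x$ to $y$. So the upper bound in Lemma \ref{twist} gives (\ref{forward}). For (\ref{backward}), apply (\ref{step}) to $e$ as well, and use the lower bound.
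\end{proof}

\section{Growth of derivatives}\label{growth}

In this section we show that the derivatives of traces grow exponentially in the total weight. The idea is to follow a determinant rather than a single direction. For each block we find one deformation that is visible in that block and has controlled size on all the earlier blocks together.

Forms take values in $E$ and are paired by the Killing form. We allow $L^2$ coefficients and weak derivatives, so that forms can be transported by bi-Lipschitz maps. By the Matsushima-Murakami formula and Raghunathan's positivity theorem, the Laplacian on $E$-valued $2$-forms on a complete hyperbolic $3$-manifold is bounded below by a universal positive constant \cite[\S2]{mfp}. So if $s$ is a closed compactly supported $2$-form, then $Gs=d^*\Delta^{-1}s$ satisfies
$$dGs=s,\qquad\|Gs\|_{L^2}\le C\|s\|_{L^2}.$$
Put $\lk(s,s')=\int_Ns\wedge Gs'$. By Stokes' theorem and completeness, $\lk$ is symmetric, and $\lk(d\zeta,s')=\int_N\zeta\wedge s'$ for compactly supported $\zeta$.

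\begin{proposition}\label{grow}
There is a uniform $c_0>0$ such that, for all large $n$, the trace of some loop in $\mathcal L_1\cup\dots\cup\mathcal L_n$ has gradient of norm at least $e^{2c_0T_n}$ at $\lambda$.
\end{proposition}

\begin{proof}
For a cohomology class $v$ put $q_i(v)=\sum_{\alpha\in\mathcal L_i}|d\tr_\alpha(v)|^2$. By compactness, $\sqrt{q_i}$ is uniformly comparable on $H^1(B_i;E)$ to the least $L^2$ norm of a representative. Define Hermitian forms on $\C^p$ by
$$\Phi_n(v)=\epsilon_\lambda|v|^2+\sum_{i\le n}q_i(v).$$
Suppose $\beta$ is a closed $L^2$ form on the complement of a product neighborhood of the end, and that this complement contains a fixed compact core and $B_1,\dots,B_{i-1}$. By admissibility, the class of $\beta$ comes from some $v\in\C^p$. If $\epsilon_\lambda>0$ is small enough, we can choose $v$ with $\epsilon_\lambda|v|^2\le\|\beta\|^2$. The blocks have disjoint interiors, so
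\begin{equation}\label{past}
\Phi_{i-1}(v)\le C\|\beta\|_{L^2}^2 .
\end{equation}
Since $\Phi_i\ge\Phi_{i-1}$, we have $\det\Phi_i/\det\Phi_{i-1}\ge\Phi_i(v)/\Phi_{i-1}(v)$ for every $v\ne0$. We make two choices of $\beta$.

\medskip
\noindent\emph{The contribution of the block.} The restriction of $\rho$ to $\pi_1(D)$ is irreducible, with noncentral boundary holonomy. So the map $H^1(D;E)\to H^1(\partial D;E)$ is onto, and its kernel has dimension $3-1=2$ or $6-4=2$. By duality the cup product on this kernel is nondegenerate. Thus there are closed forms $\theta_1,\theta_2$, compactly supported in the interior of $D$, with $\int_D\theta_1\wedge\theta_2=1$. The ranks involved are constant on our compact set of representations, so these forms can be chosen uniformly bounded.

Let $\psi^-$ and $\psi^+$ be functions of the height in $B_i$ that increase from $0$ to $1$ within $(-\frac12,0)$ and $(0,\frac12)$ respectively. Put $s_j^\pm=d\psi^\pm\wedge\theta_j$ and $\psi=\psi^--\psi^+$. Then $s_j^--s_j^+=d(\psi\theta_j)$, so
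\begin{align*}
\lk(s_1^-,s_2^+)-\lk(s_2^-,s_1^+)
&=\lk(s_1^--s_1^+,s_2^+)-\lk(s_2^--s_2^+,s_1^+)\\
&=\int\psi\,\theta_1\wedge d\psi^+\wedge\theta_2-\int\psi\,\theta_2\wedge d\psi^+\wedge\theta_1=\pm1 .
\end{align*}
We may therefore assume that $|\lk(s_1^-,s_2^+)|\ge\frac12$.

Let $\beta=Gs_2^+$. Then $\|\beta\|\le C$, and $\beta$ is closed below the copy of $S$ that contains $D\times\{0\}$. Its class pairs with $s_1^-$ to give a number of modulus at least $\frac12$, so $q_i(v)\ge c$. With (\ref{past}) this yields
\begin{equation}\label{gain1}
\det\Phi_i\ge(1+c)\det\Phi_{i-1}.
\end{equation}

\medskip
\noindent\emph{The contribution of the solid torus.} We claim that
\begin{equation}\label{gain2}
\det\Phi_i\ge\sigma_i^2e^{-CH_i}\det\Phi_{i-1}.
\end{equation}
We may assume that $\sigma\ge e^{C'H}$ for a large uniform $C'$. In particular $\gamma$ is short.

The fundamental group of $\partial V(\gamma)$ is generated by $\gamma$ and the loop $\mu$ formed by $e$ and $e'$. The image of $\mu$ in $\Gamma$ is $\gamma^k$. Deform the holonomy of this torus by
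$$\gamma\mapsto\pm\exp(Y+tY^*),\qquad\mu\mapsto\pm\exp\big(w(Y+tY^*)\big),$$
where $Y^*$ is the adjoint of $Y$ at $x$. The resulting cocycle has size at most $\Theta^C$ on $\gamma$ and $\mu$, and it has $|d\tr_\gamma|\ge c$.

Take a collar $\partial V(\gamma)\times[0,2]$ of uniform width inside the blocks. It consists of $H$ pieces of bounded geometry. So on this collar, or on its inner half, we can pass between cocycles on $\gamma,\mu$ and closed $L^2$ forms at the cost of a factor $e^{CH}$ in the norm. Represent our cocycle by a closed form $\omega$ on the collar with $\|\omega\|\le e^{CH}$. Let $\varphi$ be a cutoff function equal to $1$ on the inner half of the collar and $0$ beyond the collar. Put
$$\eta=G(d\varphi\wedge\omega),\qquad\beta=\varphi\omega-\eta .$$
Both forms have norm at most $e^{CH}$, and $\beta$ is closed outside $V(\gamma)$.

The form $\eta$ is closed on the union of $V(\gamma)$ and the inner half of the collar. Its cocycle therefore takes the same value on $\gamma^k$ as on $\mu$, and so has size at most $e^{CH}$ on both $\gamma$ and $\gamma^k$. Differentiating the lower bound of Lemma \ref{twist} gives $|d\tr_\gamma(\eta)|\le e^{CH}/\sigma$. If $C'$ is large, it follows that $|d\tr_\gamma(\beta)|\ge c$.

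Restrict $\beta$ to the part of $N$ below height $i-1$, with the trench $V(\gamma)$ removed. This is the complement of a product neighborhood of the end. We obtain $v$ with $\Phi_{i-1}(v)\le e^{CH}$ by (\ref{past}). Differentiating (\ref{backward}) gives $\Phi_i(v)\ge\sigma^2\Theta^{-C}$. This proves (\ref{gain2}).

\medskip
By (\ref{sumH}), (\ref{gain1}) and (\ref{gain2}), up to an additive constant depending on $\lambda$,
$$\log\det\Phi_n\ge\max\Big(cn,\ 2\sum_{i_0<i\le n}\log^+\sigma_i-Cn\Big).$$
A suitable convex combination of the two terms is at least $cT_n$. So the largest eigenvalue of $\Phi_n$ grows exponentially in $T_n$ at a uniform rate. Since $\Phi_n$ involves at most $Cn$ traces and $T_n\ge n-i_0$, the proposition follows.
\end{proof}

\section{Covering the boundary}\label{cover}

In this section we prove Theorem \ref{family} and deduce the results stated in the introduction. We first select good scales. Propositions \ref{hole} and \ref{wall} then treat the scales that come from small and from large weights respectively.

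Fix a small uniform $\epsilon\in(0,1)$ and a closed ball $\overline{B}(\lambda,r_0)$ in the parameter domain. For $n\geq i_0$ let $r_n\le r_0$ be the largest radius on which all the functions $u_i$ and $|f_i|$ with $i\le n$ are at most $\epsilon$. Put
$$a_n=-\log r_n,\qquad d_n=a_n-a_{n-1}\ge0.$$
The curve $\gamma_n$ belongs to the list of an earlier block. So the Schwarz lemma and (\ref{forward}) give $d_n\le C_1W_n$, with $C_1$ uniform. Proposition \ref{grow} and Cauchy's estimate give a bound in the other direction. Thus, for large $n$,
\begin{equation}\label{scales}
2c_0T_n\le a_n\le2C_1T_n .
\end{equation}

Call $i>i_0$ a \emph{record} if $a_i-a_j\ge c_0(T_i-T_j)$ whenever $i_0\le j<i$. The running maximum of $a_i-c_0T_i$ increases only at records, and then by at most $C_1W_i$. So there is a uniform $\kappa>0$ such that, for large $n$,
\begin{equation}\label{records}
\sum_{\text{records }i\le n}W_i\ge2\kappa T_n .
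\end{equation}
At a record we have $r_i<r_{i-1}$. Hence $u_i$ or $|f_i|$ has supremum $\epsilon$ on $B(\lambda,r_i)$.

\begin{proposition}\label{hole}
Given $K$ there exist $\tau>0$ and $J$, depending only on $K$, $p$ and $\chi(M)$, with the following property. Suppose $n\ge i_0+J$ is a record and $T_n-T_{n-j}\le Kj$ for $1\le j\le n-i_0$. Then $B(\lambda,r_n/\tau)$ contains a ball of radius $\tau r_n$ in which no representation is discrete and faithful.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\tau\to0$ and $J\to\infty$. The block $B_i$ deformation retracts onto the union of its lower pants and the annulus crossed by $e$, and $e$ is homotopic in $N$ to $\gamma_i^{k_i}e'$. By Lemma \ref{twist}, a loop in the first $i$ blocks can therefore be homotoped into the first $i-1$ blocks, with the new length bounded in terms of the old length and $W_i$.

Fix $j$ and apply this $j$ times. A loop of bounded length in $B_n$ becomes a loop of bounded length in the first $n-j$ blocks. By (\ref{step}) its trace is bounded on $B(\lambda,r_{n-j})$, and this ball contains $B(\lambda,e^{c_0j}r_n)$. After passing to a subsequence, the functions $\zeta\mapsto\tr\rho_{\lambda+r_n\zeta}(\alpha)$ therefore converge to entire functions on $\C^p$, for every loop $\alpha$ in the standard block.

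Since $n$ is a record and $\sigma_n$ is bounded, the limit is nonconstant for some $\alpha$. By Picard's theorem it takes a value $2\cos\theta$, with $\theta/\pi$ irrational, at some point $\zeta_0$. By assumption $\zeta_0$ is a limit of rescaled discrete and faithful parameters.

Choose a generator $\alpha'$ of the block group that does not commute with $\alpha$ in $\Gamma$. At discrete and faithful parameters, J{\o}rgensen's inequality \cite{jor} for the pair $\alpha^\nu,\alpha'$ reads
$$|\tr^2\alpha^\nu-4|\left(1+\frac{|\tr[\alpha,\alpha']-2|}{|\tr^2\alpha-4|}\right)\ge1 .$$
This passes to the limit at $\zeta_0$. It then bounds $|\sin\nu\theta|$ away from zero for all $\nu\ge1$, which is impossible.
\end{proof}

A record of large weight accounts for a long range of scales, at which we do not claim to find holes. Instead we show that $\lambda$ is very close to the hypersurface $\Im\tr\gamma_i=0$. For a dyadic cube $Q\subset\C^p$, an element $\gamma\in\Gamma$ and an integer $b$, choose a descendant $Q^{\gamma}$ of $Q$, lying $b$ generations later, whose closure contains a point where $|\Im\tr\rho_{\lambda'}(\gamma)|$ attains its maximum over $\overline Q$.

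\begin{proposition}\label{wall}
There are uniform constants $b$ and $W_*$ with the following property. Suppose $i$ is a record with $W_i\ge W_*$, and $Q$ is a dyadic cube containing $\lambda$ whose side lies between $r_ie^{d_i/4}$ and $r_ie^{d_i/2}$. Then $Q\subset B(\lambda,r_{i-1})$ and $\lambda\notin Q^{\gamma_i}$.
\end{proposition}

\begin{proof}
We have $d_i\ge c_0W_i$, which gives the first assertion. Put $F=\tr\rho'(\gamma_i)-\tr\rho(\gamma_i)$, and let $P(r)$ be the supremum of $|F|$ on $B(\lambda,r)$.

On $B(\lambda,r_i)$ the Schwarz lemma gives
$$\Theta_i^C\max_{j<i}u_j\le\exp\big(C\sqrt{W_i}-c_0W_i\big),$$
which is as small as we like. By (\ref{forward}), the supremum of $|f_i|$ on this ball is therefore at least $c$. So $\sigma_i>0$, and
$$P(r_i)\ge c/\sigma_i\ge ce^{-W_i},\qquad P(r_{i-1})\le\epsilon .$$

The function $\log P$ is convex in $\log r$, with slope at least $1$. Its slope is thus at most $4(W_i+C)/d_i\le C$ for $r\le r_ie^{3d_i/4}$. Let $r$ be the side of $Q$. The functions $F(\lambda+r\zeta)/P(r)$ form a normal family on the ball $|\zeta|<4\sqrt{2p}$, and all their limits are nonconstant. Hence $\sup_Q|\Im F|\ge cP(r)$, while $|F|\le C2^{-b}P(r)$ on the descendant of $Q$ that contains $\lambda$.

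Finally, $P(r)\ge ce^{d_i/4}/\sigma_i$, so Lemma \ref{twist} gives
$$|\Im\tr\rho(\gamma_i)|\le\exp\big(C\sqrt{W_i}-c_0W_i/4\big)P(r).$$
When $b$ and $W_*$ are large, the maximum of $|\Im\tr\rho'(\gamma_i)|$ is therefore not attained on the closure of the descendant containing $\lambda$.
\end{proof}

To use Proposition \ref{wall} we must know that there are few candidates for $\gamma_i$. Nearby parameters may have been given unrelated models, so we need a description of levels that does not refer to a model.

A \emph{marker} for a discrete and faithful $\rho'$ is a conjugacy class of noncommuting pairs in $\Gamma$ whose two elements move some common point of $\H^3$ at most $C_2$. The images of such points in the quotient manifold are the \emph{positions} of the marker. Two markers are \emph{neighbors} if they have positions at most $C_2$ apart.

By (\ref{step}), using the points $h_xx$, we can fix the uniform constant $C_2$ so that the following holds. If $\rho_{\lambda'}$ is discrete and faithful and $\lambda'\in B(\lambda,r_n)$, then the generators of each pair of pants in $B_1,\dots,B_n$ form a marker for $\rho_{\lambda'}$, and pants in a common block give neighbors.

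\begin{lemma}\label{markers}
Every admissible parameter has a finite set $Z$ of markers with the following property. Starting from a marker outside $Z$, at most $(\Delta+2)^C$ markers can be reached by chains of at most $\Delta$ neighbors that avoid $Z$.
\end{lemma}

\begin{proof}
By the Margulis lemma, positions have injectivity radius at least $c$ and lie within distance $C$ of the convex core. So boundedly many markers have a position in any given unit ball. The positions of one marker form a set of bounded diameter. Indeed, if both elements move the ends of a long segment a bounded amount, then their commutator moves its midpoint very little.

Apply Theorem \ref{model} to every degenerate end. Let $Z$ consist of the markers that are not far enough out a degenerate end for part (4) to apply. This set is finite. A chain avoiding $Z$ is shadowed by a chain of at most $C(\Delta+1)$ adjacent blocks. So it suffices to show that the adjacency graph of the blocks has uniformly polynomial growth.

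The vertices of this graph are integers, and at most $2g-2$ edges cross any cut between consecutive integers. A ball of radius $R$ has a spanning tree of diameter at most $2R$. We claim that a tree of diameter at most $2R$, with at most $\nu$ edges across each cut, has at most $(2R+1)^\nu$ vertices. Delete the edges of the path from its least vertex to its greatest. This leaves at most $2R+1$ subtrees, each with at most $\nu-1$ edges across each cut. The claim follows by induction.
\end{proof}

\begin{lemma}\label{count}
Suppose that some of the dyadic subcubes of a unit cube in $\C^p$ are \emph{tested}, and that each tested cube has one \emph{forbidden} descendant, $b$ generations later. Consider the cubes of generation $m$ that lie in no forbidden cube and have at least $s$ tested ancestors of generation at most $m-b$. Their number is at most $b\,2^{2pm}(1-2^{-2pb})^{s/b}$.
\end{lemma}

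\begin{proof}
For each such cube, at least $s/b$ of the tests occur at generations in one residue class modulo $b$. Fix the class and choose a cube at random, one generation at a time. Conditionally on the past, each test in that class is passed with probability $1-2^{-2pb}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
For each admissible $\lambda$ choose a model and a set $Z$. Increase $i_0$ so that no pair of pants in any level $i\ge i_0$ gives a marker in $Z$. There are countably many possibilities for $Z$ and for the list of markers of level $i_0$. It therefore suffices to bound, uniformly, the dimension of a set $\mathcal D$ of admissible parameters that lies in a unit cube and on which these data are constant.

Let $W_0\ge W_*$ be a large uniform constant, to be chosen below. Given $\lambda\in\mathcal D$ and a large $n$, let $m$ be $\lceil a_n/\log2\rceil$ plus a large uniform integer. By (\ref{scales}) we have $cm\le T_n\le Cm$. We will show that $\lambda$ lies in one of a family of $O(2^{(2p-\delta)m})$ cubes of side $2^{-m}$, where the family depends only on $\mathcal D$ and $m$. By (\ref{records}), one of two cases occurs.

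\medskip
\noindent\emph{Case 1: the records $i\le n$ with $W_i>W_0$ have total weight at least $\kappa T_n$.} There are at most $Cm/W_0$ such records. Proposition \ref{wall} assigns to each of them an interval of at least $cW_i$ generations. These intervals are disjoint and occur in the order of the records.

In each dyadic cube $Q$ that meets $\mathcal D$, fix a reference point $\lambda_Q\in\mathcal D\cap Q$. Also fix an enumeration of the conjugacy classes of pairs in $\Gamma$. We encode the successive curves $\gamma_i$ as follows.

Suppose that we know the markers of some level $j<i$ of $\lambda$, starting with $j=i_0$. Suppose also that we know the cube $Q$ containing $\lambda$ at the first generation of the interval assigned to $i$. Each pair of pants in level $i-1$ is joined to level $j$ through at most $\Delta=i-1-j$ blocks, all of index less than $i$. Since $\lambda_Q\in B(\lambda,r_{i-1})$, this gives a chain of neighboring markers for $\lambda_Q$ that avoids $Z$. By Lemma \ref{markers}, the markers of level $i-1$ can be specified by one of $(\Delta+2)^C$ indices. The curve $\gamma_i$ is a boundary curve of one of these pants, so it requires only a bounded further choice.

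The \emph{code} of $(\lambda,n)$ lists, for each record of weight greater than $W_0$, the endpoints of its interval, the number $\Delta$, and these indices. The numbers $\Delta$ have sum at most $Cm$. By the usual binomial estimate and the inequality of arithmetic and geometric means, the number of possible codes is at most
$$\exp\big(Cm\,(\log W_0)/W_0\big).$$

A fixed code determines a system of tests. Descend through the dyadic cubes, decoding each curve $\gamma$ on reaching the start of its interval, and stopping if decoding is impossible. Test each cube $Q$ in that interval by forbidding $Q^\gamma$. By Proposition \ref{wall}, the parameter $\lambda$ passes every test of its own code, and there are at least $cm$ of them. By Lemma \ref{count}, the parameters in Case 1 lie in at most
$$C\,2^{2pm}\exp\big(-cm+Cm\,(\log W_0)/W_0\big)$$
cubes of generation $m$. The constants here do not depend on $W_0$. We now fix $W_0$ so large that the exponent is at most $-cm/2$.

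\medskip
\noindent\emph{Case 2: the records $i\le n$ with $W_i\le W_0$ have total weight at least $\kappa T_n$.} There are at least $\kappa T_n/W_0$ such records. Put $K=2W_0/\kappa$. At most $T_n/K$ indices $i\le n$ satisfy $T_i-T_{i-j}>Kj$ for some $j$, as one sees by covering them greedily from the right by disjoint intervals. So Proposition \ref{hole} applies to at least $cm$ records. The radii of distinct records differ by a factor of at least $e^{c_0}$.

Every ball is contained in a cube of comparable size from one of the dyadic grids translated by $\{0,\frac13\}^{2p}$. So in one of these grids, at least $cm$ of the cubes containing $\lambda$ have a descendant, a uniform number of generations later, that contains no discrete and faithful parameter. Test every cube that has such a descendant, and forbid one such descendant. Lemma \ref{count} shows that the parameters in Case 2 lie in at most $C\,2^{2pm}e^{-cm}$ cubes of side $2^{-m}$.

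\medskip
We have thus found a uniform $\delta>0$ and, for each $m$, a family of $O(2^{(2p-\delta)m})$ cubes of side $2^{-m}$. Every point of $\mathcal D$ is covered for infinitely many $m$. Hence $\dim_H\mathcal D\le2p-\delta$.
\end{proof}

We may assume that $\delta\le1$. It remains to verify admissibility in the two applications.

\begin{proof}[Proof of Theorem \ref{main}]
Every discrete and faithful representation of $\Gamma$ lifts to $\SL$. The character of the lift is a smooth point of the $\SL$-character variety, with tangent space $H^1(N;E)$ of dimension $p=3|\chi(M)|$ (see \cite[Theorem 8.44]{kap} or \cite{mfp}). So $AH(M)$ is covered by the images of countably many holomorphic families, each parametrized by a ball, for which $\C^p\to H^1(N;E)$ is an isomorphism at every discrete and faithful parameter.

Convex cocompact representations form the interior of $AH(M)$ \cite{sul}, and they are dense in $AH(M)$ \cite{ns,ohs}. So the parameters with parabolics lie in countably many complex hypersurfaces. By tameness \cite{agol,cg,ends}, every other point of $\partial AH(M)$ has a degenerate end, and it is therefore admissible. Now apply Theorem \ref{family}.
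\end{proof}

\begin{proof}[Proof of Theorem \ref{bers}]
Consider the holonomy family of the projective structures on $X$, parametrized by $Q(X)$. Parameters with parabolics again lie in countably many hypersurfaces. At any other point of $\partial\mathcal B_X$, the manifold $N$ has one degenerate end and one geometrically finite end with conformal boundary $X$. We show that such a point is admissible.

The derivative of the holonomy map is injective. Up to a constant, it sends $\phi\in Q(X)$ to the class of
$$\theta_\phi=\phi(z)\,(\xi-z)^2\frac{\partial}{\partial\xi}\,dz,$$
where $z$ is a projective coordinate \cite{hub}. These forms have type $(1,0)$, so their classes form an isotropic subspace of $H^1(X;E)$. This subspace has half the dimension, so it is Lagrangian.

Foliate the geometrically finite end by the surfaces $S_t$ at distance $t$ from a smooth strictly convex surface, and pull $\theta_\phi$ back along the normal rays. On $S_t$, both $dz$ and the parabolic vector field $(\xi-z)^2\partial/\partial\xi$ have norm $O(e^{-t})$. The area of $S_t$ is $O(e^{2t})$. So $\theta_\phi$ is square integrable on this end.

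Let $\beta$ be any closed $L^2$ form on this end. The integral $\int_{S_t}\beta\wedge\theta_\phi$ is independent of $t$ and is integrable as a function of $t$, so it vanishes. Thus the class of $\beta$ is orthogonal to the Lagrangian subspace, and hence belongs to it. The point is admissible, and Theorem \ref{family} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
Unfaithful representations lie in countably many proper subvarieties. A nonabelian free subgroup of $\PSL$ that is neither discrete nor dense preserves a point or a plane in $\H^3$. Its squared traces are then real, which is a condition of positive codimension. The remaining exceptional representations are discrete and faithful but not convex cocompact. Their characters lie in $\partial AH(M)$, where $M$ is the handlebody of genus $n$. Near these representations, passing to characters has fibers of real dimension six. So by Theorem \ref{main} they form a set of dimension at most $6n-\delta$.
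\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{agol} I. Agol, Tameness of hyperbolic 3-manifolds, arXiv:math/0405568.
\bibitem{bow} B. Bowditch, The ending lamination theorem, preprint.
\bibitem{bb} J. Brock and K. Bromberg, Geometric inflexibility and 3-manifolds that fiber over the circle, \emph{J. Topol.} 4 (2011).
\bibitem{elc2} J. Brock, R. Canary and Y. Minsky, The classification of Kleinian surface groups, II, \emph{Ann. of Math.} 176 (2012).
\bibitem{brom} K. Bromberg, The space of Kleinian punctured torus groups is not locally connected, \emph{Duke Math. J.} 156 (2011).
\bibitem{cg} D. Calegari and D. Gabai, Shrinkwrapping and the taming of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem{ends} R. Canary, Ends of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem{cover} R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, \emph{Topology} 35 (1996).
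\bibitem{hk} C. Hodgson and S. Kerckhoff, Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery, \emph{J. Differential Geom.} 48 (1998).
\bibitem{hub} J. Hubbard, The monodromy of projective structures, in \emph{Riemann surfaces and related topics}, Ann. of Math. Studies 97, 1981.
\bibitem{jor} T. J{\o}rgensen, On discrete groups of M\"obius transformations, \emph{Amer. J. Math.} 98 (1976).
\bibitem{kap} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem{kr} P. Koskela and S. Rohde, Hausdorff dimension and mean porosity, \emph{Math. Ann.} 309 (1997).
\bibitem{magid} A. Magid, Deformation spaces of Kleinian surface groups are not locally connected, \emph{Geom. Topol.} 16 (2012).
\bibitem{cusps} C. McMullen, Cusps are dense, \emph{Ann. of Math.} 133 (1991).
\bibitem{renorm} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, 1996.
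\bibitem{mfp} P. Menal-Ferrer and J. Porti, Twisted cohomology for hyperbolic three manifolds, \emph{Osaka J. Math.} 49 (2012).
\bibitem{elc1} Y. Minsky, The classification of Kleinian surface groups, I, \emph{Ann. of Math.} 171 (2010).
\bibitem{out} Y. Minsky, On dynamics of $Out(F_n)$ on $\textup{PSL}_2(\C)$ characters, \emph{Israel J. Math.} 193 (2013).
\bibitem{mj} M. Mj, Cannon-Thurston maps for Kleinian groups, \emph{Forum Math. Pi} 5 (2017).
\bibitem{ns} H. Namazi and J. Souto, Non-realizability and ending laminations: proof of the density conjecture, \emph{Acta Math.} 209 (2012).
\bibitem{ohs} K. Ohshika, Realising end invariants by limits of minimally parabolic, geometrically finite groups, \emph{Geom. Topol.} 15 (2011).
\bibitem{pliss} V. Pliss, On a conjecture of Smale, \emph{Differ. Uravn.} 8 (1972).
\bibitem{shi} M. Shishikura, The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets, \emph{Ann. of Math.} 147 (1998).
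\bibitem{sul} D. Sullivan, Quasiconformal homeomorphisms and dynamics II, \emph{Acta Math.} 155 (1985).
\bibitem{zal} L. Zalcman, A heuristic principle in complex function theory, \emph{Amer. Math. Monthly} 82 (1975).
\end{thebibliography}

\end{document}
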